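\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\la{\lambda}
\def\La{\Lambda}
\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}

\title[Non-convexity of the attainable set]{The attainable set of the first two Dirichlet eigenvalues is not convex in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A long-standing conjecture states that the pairs $(\la_1(\Om),\la_2(\Om))$ of the first two Dirichlet eigenvalues of open sets $\Om\subset\R^N$ of unit measure form a convex subset of the plane. We disprove it in every sufficiently large dimension. In these dimensions we also show that the minimizers of $t\la_1+(1-t)\la_2$ jump at a critical value of $t$, where two minimizers with different eigenvalues coexist. This disproves the isospectral conjecture of Mazzoleni and Zucco.

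The main tool is an extension of the Krahn--Szeg\H{o} inequality to functions with overlapping supports, in which the overlap is measured by an entropy.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Dirichlet eigenvalues, attainable set, Krahn--Szeg\H{o} inequality, entropy, high dimension.

\smallskip
\noindent\textbf{Mathematics Subject Classification:} 35P15, 49Q10, 49R05.

\section{Introduction}

A basic question of spectral optimization is to decide which numbers can be the lowest eigenvalues of a set of given measure. Let $\la_1(\Om)\le\la_2(\Om)$ be the first two eigenvalues of the Dirichlet Laplacian on an open set $\Om\subset\R^N$ of finite measure, and let $P_\Om:=(\la_1(\Om),\la_2(\Om))$. Every optimization problem for these eigenvalues under a measure constraint is an optimization problem over the \emph{attainable set}
\[
\E:=\{P_\Om\;:\;\Om\subset\R^N\text{ open},\ |\Om|=1\}.
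\]
Let $B$ be the ball of unit measure and let $\Theta$ be the union of two disjoint balls of measure $1/2$. For $|\Om|=1$, the Faber--Krahn and Krahn--Szeg\H{o} inequalities read
\[
\la_1(\Om)\ge\la_1(B),\qquad \la_2(\Om)\ge\la_2(\Theta)=\la_1(\Theta)=2^{2/N}\la_1(B).
\]
By the Ashbaugh--Benguria inequality \cite{AB} and by scaling, $\partial\E$ consists of two explicit half-lines and of a curve $\mathcal C$ from $P_B$ to $P_\Theta$. This curve is not known.

Wolf and Keller \cite{WK} computed $\mathcal C$ numerically for $N=2$ (see also \cite{AH}). Their picture led to the conjecture that \emph{$\E$ is convex}, which is discussed in \cite{But} and is stated for general $N$ in \cite{BNP} and \cite[Conjecture 4.1]{MZ}. Bucur, Buttazzo and Figueiredo \cite{BBF}, working with quasi-open sets, proved that $\E$ is closed and is convex in the two coordinate directions. The tangent to $\mathcal C$ is vertical at $P_B$ \cite{WK,MZ} and horizontal at $P_\Theta$ \cite{BNP}. More information near the two endpoints, in a fixed dimension, comes from stability inequalities \cite{BP,BLNP,dV,ZZ}.

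The supporting lines of $\E$ correspond to the problems
\begin{equation}\label{P}
\min\{t\la_1(\Om)+(1-t)\la_2(\Om)\;:\;\Om\subset\R^N\text{ open},\ |\Om|=1\},\qquad t\in(0,1),
\end{equation}
studied in \cite{WK,OK,IM,MZ}. Mazzoleni and Zucco conjectured that, for each $t$, all minimizers of \eqref{P} have the same first two eigenvalues, and observed that this would imply the convexity of $\E$ \cite[Conjecture 4.4 and Proposition 4.5]{MZ}. We record the existence results that we need for \eqref{P}.

\begin{theorem}[\cite{Bu,MP,BMPV}]\label{teo.known}
\emph{i)} If $\Om_n$ are open sets of unit measure with $P_{\Om_n}\to(x,y)$, there is a bounded quasi-open set of unit measure with $\la_1\le x$ and $\la_2\le y$.

\emph{ii)} For $t\in(0,1)$, the functional in \eqref{P} has a minimizer among quasi-open sets of unit measure. For each such minimizer there is an open one with the same first two eigenvalues.
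\end{theorem}

Part i) is \cite[Theorem A]{MP} applied to $\max\{\la_1-x,\la_2-y\}$. The last assertion of ii) is proved in \cite{BMPV}.

\smallskip
Our main result is that the convexity conjecture is false.

\begin{theorem}\label{teo.1}
There is $N_0$ such that $\E$ is not convex for any $N\ge N_0$. More precisely, there is an absolute constant $c>0$ with the following property. For every $N\ge N_0$ there are a smooth star-shaped set $\Om_N$ of unit measure and a point $(x,y)$ on the segment from $P_\Theta$ to $P_{\Om_N}$ such that no open set $\Om$ with $|\Om|\le1$ satisfies both
\begin{equation}\label{forbidden}
\la_1(\Om)\le x+c\,\frac{\la_1(B)}N\qquad\text{and}\qquad \la_2(\Om)\le y+c\,\frac{\la_1(B)}N.
\end{equation}
\end{theorem}

The natural coordinates for large $N$ are the \emph{normalized eigenvalues} and the \emph{normalized gap}
\[
\ell_i(\Om):=\frac N2\Big(\frac{\la_i(\Om)}{\la_1(B)}-1\Big),\qquad g(\Om):=\ell_2(\Om)-\ell_1(\Om).
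\]
This change of coordinates is affine. As $N\to\infty$, the images of $P_B$ and $P_\Theta$ tend to $(0,2)$ and $(\log2,\log2)$. So the defect of convexity in Theorem~\ref{teo.1} is at least a fixed fraction of the distance between the endpoints of $\mathcal C$.

We deduce Theorem~\ref{teo.1} from a description of $\mathcal C$ near $P_\Theta$. For $d>0$ let
\[
G_N(d):=\sup\{\log2-\ell_1(\Om)\;:\;\Om\subset\R^N\text{ open},\ |\Om|\le1,\ \ell_2(\Om)\le\log2+d\}.
\]
This is the largest gain in the first eigenvalue that a loss $d$ in the second one allows.

\begin{theorem}\label{teo.2}
As $d\downarrow0$,
\begin{align*}
\liminf_{N\to\infty}G_N(d)&\ge d+\Big(\frac\pi2-o(1)\Big)\frac d{\log(1/d)},\\
\limsup_{N\to\infty}G_N(d)&\le d+\big(\pi+o(1)\big)\frac d{\log(1/d)}.
\end{align*}
\end{theorem}

Thus the horizontal tangent of \cite{BNP} disappears as $N\to\infty$. In the limit, the curve leaves $P_\Theta$ with slope $-1$ and then passes \emph{below} its tangent line, which convexity forbids.

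For problem \eqref{P} the consequence is that the minimizers do not deform continuously from two balls to one ball.

\begin{theorem}\label{teo.3}
There are constants $0<t_0<t_1<1/2$ and $g_1>0$, and a sequence $\delta_N\to0$, such that for every large $N$ there is $t_N\in[t_0,t_1]$ with the following properties:
\begin{itemize}
\item[i)] for $t<t_N$ every minimizer of \eqref{P} has $g\le\delta_N$;
\item[ii)] for $t>t_N$ every minimizer of \eqref{P} has $g\ge g_1$;
\item[iii)] for $t=t_N$ every minimizer is of one of these two kinds, and both kinds occur.
\end{itemize}
In particular, the isospectral conjecture of \cite{MZ} is false for large $N$.
\end{theorem}

We do not compute $N_0$. Both conjectures remain open in low dimensions, including the plane.

\smallskip
The main difficulty is the upper bound in Theorem~\ref{teo.2}, which concerns arbitrary open sets. The classical proof of the Krahn--Szeg\H{o} inequality uses two functions with disjoint supports, and it does not see $\la_1$. In Theorem~\ref{teo.entropy} we extend the inequality to functions that overlap, at a cost equal to their mixing entropy. We apply this to two truncated combinations of the first two eigenfunctions. They overlap only on a set of small measure, where the Faber--Krahn inequality shows that the cost is small compared with the gap.

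Several ingredients come from earlier work. The proof of Theorem~\ref{teo.entropy} uses Talenti's differential inequality \cite{Ta}, and Lemma~\ref{lem.lower} is an asymptotic version, for approximate eigenfunctions, of Chiti's reverse H\"older inequality \cite{Ch}. Obtaining an entropy by differentiating in an exponent is a standard device \cite{Ga,Be}. So is the passage from high-dimensional spheres to the Gaussian measure, used for instance in \cite{DEFFL}. The attraction between two distant bumps in Proposition~\ref{prop.competitor} is analogous to the binding mechanism of \cite{GLN} for orthonormal systems.

\smallskip
In Section~\ref{sec.entropy} we prove the entropy inequality. In Section~\ref{sec.comb} we estimate $\la_1+\la_2$ from both sides and prove Theorem~\ref{teo.3}. Section~\ref{sec.atta} contains the proofs of Theorems~\ref{teo.1} and~\ref{teo.2}. The estimates on the ball are collected in Appendix~\ref{appendix}.

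\smallskip
\noindent\textbf{Notation.} From now on $N$ is large and, unless otherwise stated, $\Om\subset\R^N$ is open with $|\Om|\le1$. We write $\|\cdot\|$ for the $L^2$ norm and call $w$ \emph{normalized} if $\|w\|=1$. The ball $B$ is centered at the origin and has radius $R$. Its positive normalized first eigenfunction is $z$, and $\La:=\la_1(B)=j^2/R^2$, where $j$ is the first positive zero of $J_\nu$ and $\nu=N/2-1$. We set
\[
Q(v,w):=\frac N{2\La}\int(\nabla v\cdot\nabla w-\La vw)\,dx,\qquad \ell(w):=\frac{Q(w,w)}{\|w\|^2}.
\]
The eigenvalues of $Q$ on $H^1_0(\Om)$ are the numbers $\ell_i(\Om)\ge0$. For $w\ge0$, we denote by $w^*$ the decreasing rearrangement on $(0,1)$ and by $w^\sharp$ the Schwarz symmetrization. For $w\in H^1_0(\Om)\setminus\{0\}$, the Faber--Krahn inequality gives
\begin{equation}\label{FK}
|\{w\ne0\}|\ge\Big(1+\frac{2\ell(w)}N\Big)^{-N/2}\ge e^{-\ell(w)}.
\end{equation}

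\section{A Krahn--Szeg\H{o} inequality for overlapping functions}\label{sec.entropy}

\begin{defin}
For normalized functions $w_1,\dots,w_k$ we set, with $0\log0=0$,
\[
I(w_1,\dots,w_k):=\frac1k\sum_{i=1}^k\int w_i^2\log\frac{w_i^2}\rho\,dx,\qquad \rho:=\frac1k\sum_{i=1}^kw_i^2.
\]
\end{defin}

This is the mutual information between a uniformly chosen index $i$ and a point with density $w_i^2$. We have $I\le\log k$, with equality for disjoint supports. In that case \eqref{FK} shows that the mean of the numbers $\ell(w_i)$ is at least $I$. We shall prove that this remains true for arbitrary functions, up to an error which vanishes as $N\to\infty$.

The proof compares $L^p$ norms with $p<2$. Set
\[
A:=\frac{N^{3/2}}{\sqrt2\,j},\qquad L:=\frac N{\sqrt{j^2-\nu^2}}.
\]
These numbers are of order $N^{1/2}$ and $N^{1/3}$, respectively (Lemma~\ref{lem.ball}). The \emph{profile} of a nonnegative $w\in H^1_0(\Om)$ is
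\[
\psi_w(\sigma):=A\,e^{-\sigma/2}\,w^*(e^{-\sigma}),\qquad\sigma>0.
\]
It is locally absolutely continuous. For $p\in[1,2)$ put $\kappa:=1-p/2$ and $c_p:=\int_0^\infty\sigma^pe^{-\kappa\sigma}d\sigma$. A change of variables gives
\begin{equation}\label{Lp}
A^p\int w^p\,dx=\int_0^\infty\psi_w^p\,e^{-\kappa\sigma}\,d\sigma,\qquad A^2\|w\|^2=\int_0^\infty\psi_w^2\,d\sigma.
\end{equation}

We use Talenti's argument in the following form. Let $\Pi(s):=Ns^{1-1/N}/R$ be the perimeter of a ball of measure $s$. Let $0<s<s'<1$ be such that $D:=w^*(s)-w^*(s')>0$, and put $T:=\min\{(w-w^*(s'))_+/D,\,1\}$. The P\'olya--Szeg\H{o} and Cauchy--Schwarz inequalities give $\int|\nabla T|^2\ge\Pi(s)^2/(s'-s)$. Since $\int\nabla w\cdot\nabla T=D\int|\nabla T|^2$, we obtain
\begin{equation}\label{talenti}
\Pi(s)^2\,\frac{w^*(s)-w^*(s')}{s'-s}\le\La\Big(\int wT\,dx+\frac2NQ(w,T)\Big).
\end{equation}

In the next two lemmas $K\ge1$ and $p\in[1,2)$ are fixed. The terms $o(1)$ tend to zero as $N\to\infty$, uniformly in the set and in the function.

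\begin{lemma}\label{lem.upper}
Let $w\in H^1_0(\Om)$ be nonnegative and normalized. Assume that $Q(w,\varphi)\le K\|\varphi\|$ for all nonnegative $\varphi\in H^1_0(\Om)$. Then
\[
A^p\int w^p\,dx\le c_p+o(1).
\]
\end{lemma}

\begin{proof}
We write $\psi=\psi_w$. The constants $C$ depend only on $K$.

\smallskip
\emph{i) A rough estimate of the profile.} Taking $\varphi=w$ we find $\ell(w^\sharp)\le\ell(w)\le K$. By Lemma~\ref{lem.ball}~iii), the function $h:=\psi/\psi_z$ satisfies
\[
\int_0^\infty\psi_z^2(h-1)^2\,d\sigma=A^2\|w^\sharp-z\|^2\le\frac{CN}L,\qquad\int_0^\infty\psi_z^2(h')^2\,d\sigma\le K.
\]
By Lemma~\ref{lem.ball}~ii) we have $\psi_z\ge\sigma/2$ on $(0,L]$, so that $\int_{L/2}^L\psi_z^2\ge N/C$. The first estimate therefore gives a point $\sigma_0\in[L/2,L]$ with $|h(\sigma_0)-1|\le CL^{-1/2}$. The second one and the Cauchy--Schwarz inequality give $|h(\sigma)-h(\sigma_0)|\le C\sigma^{-1/2}$ on $(0,L]$. Using Lemma~\ref{lem.ball}~ii) again, we get
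\begin{equation}\label{rough}
|\psi(\sigma)-\sigma|\le C\big(\sqrt\sigma+\sigma^2/L\big)\qquad\text{for }0<\sigma\le L.
\end{equation}
Beyond $L$, H\"older's inequality and \eqref{Lp} give, for every $p\in[1,2)$,
\begin{equation}\label{tail}
\int_L^\infty\psi^pe^{-\kappa\sigma}\,d\sigma\le A^pe^{-\kappa L}.
\end{equation}

\smallskip
\emph{ii) A differential inequality.} In \eqref{talenti} we have $0\le T\le1$ and $|\{T>0\}|\le s'$. Letting $s'\downarrow s$ we obtain
\[
-\Pi(s)^2(w^*)'(s)\le\La\Big(\int_0^sw^*+\frac{2K}N\sqrt s\Big)\qquad\text{for a.e. }s\in(0,1);
\]
this is trivial where $(w^*)'=0$. Define
\[
\Psi(\sigma):=\frac12\int_\sigma^\infty e^{(\sigma-\tau)/2}\psi(\tau)\,d\tau,\qquad\text{so that}\qquad\Psi'=\frac{\Psi-\psi}2.
\]
With $s=e^{-\sigma}$, the last inequality becomes
\begin{equation}\label{ode}
0\le e^{2\sigma/N}\Big(\psi'+\frac\psi2\Big)\le\frac{2j^2}{N^2}\Big(\Psi+\frac{KA}N\Big).
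\end{equation}

\smallskip
\emph{iii) The slope of the profile.} Let $M:=\sqrt L$. From \eqref{rough}, and from \eqref{tail} with $p=1$, we have $|\Psi(\sigma)-\sigma|\le C\sqrt M$ on $(0,M]$. Moreover $2j^2/N^2=1/2+O(M^{-4})$ and $A/N=O(M^{-3})$. Hence \eqref{ode} gives, a.e. on $(0,M)$,
\[
\psi'\le\Psi'+CM^{-3},\qquad\text{and so}\qquad\Psi''=\frac{\Psi'-\psi'}2\ge-CM^{-3}.
\]
For $\sigma\le M/2$ it follows that
\[
\Psi'(\sigma)\le\frac{\Psi(M)-\Psi(M/2)}{M/2}+CM^{-2}\le1+CM^{-1/2}.
\]
The same bound then holds for $\psi'$. Since $\psi(0^+)=0$, we get $\psi(\sigma)\le(1+CM^{-1/2})\sigma$ on $(0,M/2]$. On $[M/2,L]$ we have $\psi\le C\sigma$ by \eqref{rough}. Inserting these two bounds and \eqref{tail} into \eqref{Lp} proves the lemma.
\end{proof}

Let $E_K(\Om)$ be the finite-dimensional space spanned by the eigenfunctions with $\ell_i(\Om)\le K$. For a normalized $v\in E_K(\Om)$ there is $\hat v\in E_K(\Om)$ such that
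\begin{equation}\label{hat}
Q(v,\varphi)=\int\hat v\varphi\,dx\quad\text{for all }\varphi\in H^1_0(\Om),\qquad\|\hat v\|\le K.
\end{equation}

\begin{lemma}\label{lem.lower}
Every normalized $v\in E_K(\Om)$ satisfies
\[
A^p\int|v|^p\,dx\ge c_p\,e^{-\kappa\ell(v)}-o(1).
\]
\end{lemma}

\begin{proof}
Let $w:=|v|$, $F:=\hat v\,\mathrm{sign}(v)$ and $m:=|\{w>0\}|$. The function $v$ is analytic in $\Om$. It is annihilated by a product of operators $\Delta+\la_i$ with $\la_i>0$, so it cannot be a nonzero constant on a component of $\Om$. Thus every set $\{w=t\}$ with $t>0$ is negligible. Consequently $S(x):=|\{w>w(x)\}|$ is a measure-preserving map from $\{w>0\}$ to $(0,m)$, and $w=w^*(S)$ a.e. on this set.

Testing \eqref{hat} with $T\,\mathrm{sign}(v)$, which is an odd Lipschitz function of $v$, gives $Q(w,T)=\int FT$. Letting $s'\downarrow s$ in \eqref{talenti} we obtain
\begin{equation}\label{signed}
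-\Pi(s)^2(w^*)'(s)\le\La\int_{\{w>0,\ S\le s\}}\Big(w+\frac2NF\Big)dx\qquad\text{for a.e. }s\in(0,m).
\end{equation}
The right-hand side is continuous in $s$, nonnegative on $(0,m)$ and constant on $[m,1]$. Hence \eqref{signed} holds a.e. on $(0,1)$.

Fix $b_0>0$. For $0<b\le b_0$, let $\zeta$ be the positive normalized first eigenfunction of the centered ball of measure $e^{-b}$, extended by zero. We multiply \eqref{signed} by $-(\zeta^*)'\ge0$ and integrate. Since $\int Fw=\ell(v)$, the result is
\begin{equation}\label{chiti}
Q(w^\sharp,\zeta)\le\int_{\{w>0\}}F\,\zeta^*(S)\,dx\le\ell(v)+K\|\zeta-w^\sharp\|.
\end{equation}
The eigenvalue of $\zeta$ is $e^{2b/N}\La$, and $\int\zeta=2Ae^{-b/2}/N$ by Lemma~\ref{lem.ball}~i). Testing the equation of $\zeta$ with $(w^\sharp-w^*(e^{-b}))_+$, we find
\[
Q(w^\sharp,\zeta)=\frac N2\big(e^{2b/N}-1\big)\int w^\sharp\zeta\,dx-e^{2b/N}\psi_w(b).
\]
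Both $\ell(w^\sharp)$ and $\ell(\zeta)$ are bounded, so $\|\zeta-w^\sharp\|=o(1)$ by Lemma~\ref{lem.ball}~iii). Therefore \eqref{chiti} yields $\psi_w(b)\ge b-\ell(v)-o(1)$, uniformly for $b\le b_0$. Finally,
\[
\int_0^\infty(b-\ell(v))_+^p\,e^{-\kappa b}\,db=c_p\,e^{-\kappa\ell(v)}.
\]
Since $b_0$ is arbitrary, the lemma follows from \eqref{Lp}.
\end{proof}

\begin{theorem}[Entropy form of the Krahn--Szeg\H{o} inequality]\label{teo.entropy}
For every $k\ge2$ there are numbers $\eps_{N,k}\ge0$, tending to zero as $N\to\infty$, such that
\begin{equation}\label{entropy}
I(w_1,\dots,w_k)\le\frac1k\sum_{i=1}^k\ell(w_i)+\eps_{N,k}
\end{equation}
for every open $\Om\subset\R^N$ with $|\Om|\le1$ and all normalized $w_1,\dots,w_k\in H^1_0(\Om)$.
\end{theorem}

\begin{proof}
In the first two steps we fix $K\ge1$ and take normalized $v_1,\dots,v_k\in E_K(\Om)$. We write $\bar\ell:=\frac1k\sum\ell(v_i)$.

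\smallskip
\emph{i) An inequality for $p<2$.} Fix $\delta\in(0,1)$ and set
\[
p:=\frac2{1+\delta},\qquad W:=\Big(\frac1k\sum|v_i|^p\Big)^{1/p}\in H^1_0(\Om).
\]
Then $1/k\le\|W\|\le1$. By duality, $W$ is the maximum of the functions $\sum a_iv_i$ over a fixed compact set of vectors $a\in[-1,1]^k$. By \eqref{hat}, each of them satisfies
\[
-\Delta\sum a_iv_i\le\La\Big(W+\frac2N\sum|\hat v_i|\Big)\quad\text{in }\Om.
\]
The same bound holds for $-\Delta W$ in the sense of distributions. To see this, subtract locally a potential of the right-hand side and recall that a continuous supremum of subharmonic functions is subharmonic. By density, $Q(W,\varphi)\le kK\|\varphi\|$ for all nonnegative $\varphi\in H^1_0(\Om)$.

We apply Lemma~\ref{lem.upper} to $W/\|W\|$, with constant $k^2K$, and Lemma~\ref{lem.lower} to each $v_i$. Since $\int W^p=\frac1k\sum\int|v_i|^p$, we obtain
\[
e^{-\kappa\bar\ell}\le\frac1k\sum e^{-\kappa\ell(v_i)}\le\|W\|^p+o(1).
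\]
Raising to the power $2/p$ and using $2\kappa/p=\delta$, we arrive at
\begin{equation}\label{beckner}
1-\delta\bar\ell\le e^{-\delta\bar\ell}\le\|W\|^2+o(1).
\end{equation}

\smallskip
\emph{ii) The limit $p\to2$.} Let $\rho=\frac1k\sum v_i^2$ and, where $\rho>0$, let $b_i:=v_i^2/\rho$. Then
\[
W^2=\rho\,\Big(\frac1k\sum b_i^{1/(1+\delta)}\Big)^{1+\delta}.
\]
At $\delta=0$ the factor multiplying $\rho$ equals $1$ and has derivative $-\frac1k\sum b_i\log b_i$. Its second derivative is bounded on $[0,1]$ by a constant depending only on $k$, because $0\le b_i\le k$ and $\max b_i\ge1$. Hence $\|W\|^2\le1-\delta I(v_1,\dots,v_k)+C_k\delta^2$. We insert this into \eqref{beckner}, let $N\to\infty$, and then let $\delta\to0$. This gives
\begin{equation}\label{lowmodes}
I(v_1,\dots,v_k)\le\bar\ell+o(1),
\end{equation}
with an error depending only on $N$, $k$ and $K$.

\smallskip
\emph{iii) Arbitrary functions.} Since $I\le\log k$ and $\ell\ge0$, we may assume that $\ell(w_i)\le K_0:=k\log k$ for all $i$. For $K>K_0$, let $v_i$ be the orthogonal projection of $w_i$ onto $E_K(\Om)$, divided by its norm. The spectral decomposition gives
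\[
\ell(v_i)\le\ell(w_i),\qquad\|v_i-w_i\|\le2\sqrt{K_0/K}.
\]
The integrand of $I$ is a $C^1$ function on $\R^k$, homogeneous of degree two. So $I$ is Lipschitz in $L^2$ on $k$-tuples of normalized functions, with a constant depending only on $k$. By \eqref{lowmodes}, inequality \eqref{entropy} holds with error $C_kK^{-1/2}+o(1)$. As $K$ is arbitrary, the proof is complete.
\end{proof}

We mostly use the case $k=2$, and we write $\eps_N:=\eps_{N,2}$. For $a,b\ge0$ let
\begin{equation}\label{H}
H(a,b):=a\log\Big(1+\frac ba\Big)+b\log\Big(1+\frac ab\Big)=\int_0^\infty\min\{\tau a,b\}\,\frac{d\tau}{\tau(1+\tau)},
\end{equation}
with $H=0$ if $ab=0$. The identity follows by splitting the integral at $\tau=b/a$. It shows that $H$ is nondecreasing in each variable and that $\int H(a,b)\le H(\int a,\int b)$ for nonnegative functions $a,b$. For $k=2$, inequality \eqref{entropy} reads
\begin{equation}\label{two}
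\ell(w_1)+\ell(w_2)\ge2\log2-\int H(w_1^2,w_2^2)\,dx-2\eps_N.
\end{equation}

\section{Convex combinations of the first two eigenvalues}\label{sec.comb}

\subsection{Preliminary properties}

We write $\ell_1,\ell_2,g$ for the quantities associated with $\Om$. We choose orthonormal eigenfunctions $u_1\ge0$ and $u_2$, each supported in a single component of $\Om$. If these components are different, \eqref{FK} gives $e^{-\ell_1}+e^{-\ell_2}\le1$, and hence
\begin{equation}\label{disconnected}
\ell_1+\ell_2\ge2\log2,\qquad\ell_2\ge\log(1+e^g).
\end{equation}
Otherwise we may replace $\Om$ by the common component, and we speak of the \emph{connected case}. Then $u_1>0$ and $g>0$, and we set
\[
f:=\frac{u_2}{u_1},\qquad d\mu:=u_1^2\,dx,\qquad\text{so that}\qquad\int d\mu=\int f^2d\mu=1,\quad\int f\,d\mu=0.
\]

\begin{lemma}\label{lem.identities}
In the connected case the following hold.
\begin{itemize}
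\item[i)] If $a\in\R$ and $w=(u_2-au_1)_+$, then
\[
Q(w,w)=\ell_1\|w\|^2+g\int f(f-a)_+\,d\mu.
\]
\item[ii)] If $\chi:\R\to\R$ is Lipschitz with compact support, then $v=u_1\chi(f)$ belongs to $H^1_0(\Om)$ and
\[
Q(v,v)\le\ell_1\|v\|^2+\frac g2\int_\R(\chi')^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For i), note that $Q(w,w)=Q(u_2-au_1,w)=\int(\ell_2u_2-a\ell_1u_1)w$.

For ii), let $\Xi$ be the primitive of $(\chi')^2$ with $|\Xi|\le\frac12\int_\R(\chi')^2$. The functions $v$, $u_1\chi(f)^2$, $u_1\Xi(f)$ and $u_2\Xi(f)$ are Lipschitz functions of $(u_1,u_2)$ vanishing at the origin, so they belong to $H^1_0(\Om)$. Almost everywhere,
\begin{align*}
|\nabla v|^2&=\nabla u_1\cdot\nabla\big(u_1\chi(f)^2\big)+u_1^2\,\chi'(f)^2|\nabla f|^2\\
&=\nabla u_1\cdot\nabla\big(u_1\chi(f)^2\big)+\nabla u_2\cdot\nabla\big(u_1\Xi(f)\big)-\nabla u_1\cdot\nabla\big(u_2\Xi(f)\big).
\end{align*}
The equations of $u_1$ and $u_2$ then give $Q(v,v)=\ell_1\|v\|^2+g\int f\,\Xi(f)\,d\mu$. We conclude because $\int|f|\,d\mu\le1$.
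\end{proof}

Next we show that a nearly optimal second eigenvalue forces a small gap, uniformly in the dimension.

\begin{lemma}\label{lem.gap}
For every $\bar g>0$ there is $c(\bar g)>0$ such that, for all large $N$, every $\Om$ with $g\ge\bar g$ satisfies $\ell_2\ge\log2+c(\bar g)$.
\end{lemma}

\begin{proof}
By \eqref{disconnected} we only have to treat the connected case, and we may assume $\ell_2\le3/4$. Let $v_\pm$ be the positive and negative parts of $u_2$, divided by their norms, and let $m_\pm:=\int u_1v_\pm$. Then $\ell(v_\pm)=\ell_2$. The inequality $\log(1+s^2)\le s$ for $s\ge0$ and Theorem~\ref{teo.entropy} give
\[
\log3-\frac23(m_++m_-)\le I(u_1,v_+,v_-)\le\frac34+\eps_{N,3}.
\]
Since $\log3-3/4>1/3$, we have $m_++m_-\ge1/2$ for large $N$. Changing the sign of $u_2$ if necessary, we may assume $m_+\ge1/4$.

For $\eta\in(0,1)$ let $n:=\|v_++\eta u_1\|\in[1,2]$ and $w:=(v_++\eta u_1)/n$. Then
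\[
\ell(w)=\ell_2-g\,\frac{2\eta m_++\eta^2}{n^2}\le\ell_2-\frac{\bar g\eta}8.
\]
Where $v_->0$ we have $w\le\eta u_1$, so $\int H(w^2,v_-^2)\le H(\eta^2,1)$. Applying \eqref{two} to $w$ and $v_-$, we get
\[
2\ell_2\ge2\log2+\frac{\bar g\eta}8-H(\eta^2,1)-2\eps_N.
\]
Since $H(\eta^2,1)=o(\eta)$ as $\eta\to0$, it suffices to fix $\eta$ small in terms of $\bar g$.
\end{proof}

\subsection{A lower bound for the sum}

For small $g>0$ define
\[
\theta(g):=\frac1{\log^2(1/g)},\qquad\omega(g):=5\theta(g)+\frac\pi{2\big(1-\theta(g)^2\big)\log\big(\theta(g)/(4g)\big)},
\]
and let $\omega(0):=0$. Then
\begin{equation}\label{omega}
\omega(g)=\frac{\pi/2+o(1)}{\log(1/g)}\qquad\text{as }g\downarrow0.
\end{equation}
We fix an absolute constant $g_0>0$ so small that, on $(0,g_0]$, we have $4g<\theta(g)\le1/4$ and the function $\omega$ is increasing and at most $1/4$.

\begin{prop}\label{prop.sum}
If $g\le g_0$, then
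\[
\ell_1+\ell_2\ge2\log2-g\,\omega(g)-2\eps_N.
\]
\end{prop}

\begin{proof}
We may assume $\ell_1+\ell_2<2\log2$. By \eqref{disconnected} we are then in the connected case, and
\begin{equation}\label{apriori}
\ell_1<\log2,\qquad\ell_2<\log2+g/2.
\end{equation}
We write $\theta=\theta(g)$.

\smallskip
\emph{i) Choice of two levels of $f$.} For $0\le a<\sup f$, Lemma~\ref{lem.identities}~i) gives
\[
\ell\big((u_2-au_1)_+\big)=\ell_2+g\,r(a),\qquad r(a):=\frac{a\int(f-a)_+\,d\mu}{\int(f-a)_+^2\,d\mu}.
\]
The function $r$ is continuous and $r(0)=0$. It is also unbounded. Indeed, if $\sup f<\infty$, then $r(a)\ge a/(\sup f-a)$. If $\sup f=\infty$, then $|\{f>a\}|\to0$ as $a\to\infty$, and $r(a)\to\infty$ by \eqref{FK}.

We can therefore choose $\alpha>0$ with $r(\alpha)=1/\theta$. By \eqref{FK} and \eqref{apriori},
\begin{equation}\label{volume}
|\{f>\alpha\}|\ge\tfrac12\,e^{-g/2-g/\theta}\ge\tfrac12-g/\theta.
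\end{equation}
Let $\mu_+:=\mu(\{f>\alpha\})$. The equality $r(\alpha)=1/\theta$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{tails}
\int(f-\alpha)_+\,d\mu\le\theta\alpha\mu_+,\qquad\int(f-\alpha)_+^2\,d\mu\le\theta^2\alpha^2\mu_+.
\end{equation}
The same argument for $-f$ gives a level $\beta>0$ for which the analogues of \eqref{volume} and \eqref{tails} hold, with $\mu_-:=\mu(\{f<-\beta\})$. In particular
\begin{equation}\label{neck}
|\{-\beta<f<\alpha\}|\le2g/\theta.
\end{equation}

\smallskip
\emph{ii) The product of the levels.} We adapt the variance bound of Bhatia and Davis \cite{BD}. The function $(\alpha-f)(f+\beta)$ has $\mu$-integral $\alpha\beta-1$, and it is negative only where $f>\alpha$ or $f<-\beta$. By \eqref{tails},
\[
\int_{\{f>\alpha\}}(f-\alpha)(f+\beta)\,d\mu\le\big((\theta^2+\theta)\alpha^2+\theta\alpha\beta\big)\mu_+,
\]
and a symmetric estimate holds on $\{f<-\beta\}$. Since $\alpha^2\mu_++\beta^2\mu_-\le1$ and $\mu_++\mu_-\le1$, we obtain $\alpha\beta-1\ge-\theta-\theta^2-\theta\alpha\beta$. Hence $\alpha\beta\ge1-2\theta$, and
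\begin{equation}\label{alphabeta}
\frac1{1+\alpha^2}+\frac1{1+\beta^2}=1+\frac{1-\alpha^2\beta^2}{(1+\alpha^2)(1+\beta^2)}\le1+4\theta.
\end{equation}

\smallskip
\emph{iii) The energy of the test functions.} Let
\[
w_1:=\frac{(u_2+\beta u_1)_+}{n_1},\qquad w_2:=\frac{(\alpha u_1-u_2)_+}{n_2},
\]
where $n_1$ and $n_2$ are the norms of the numerators. We have $n_2^2=1+\alpha^2-\int(f-\alpha)_+^2\,d\mu$, and similarly for $n_1$. So \eqref{tails} gives
\begin{equation}\label{norms}
n_1^2\ge(1-\theta^2)(1+\beta^2),\qquad n_2^2\ge(1-\theta^2)(1+\alpha^2).
\end{equation}
Moreover $\int f(f+\beta)_+\,d\mu\le\int f(f+\beta)\,d\mu=1$, and likewise for $-f$ and $\alpha$. By Lemma~\ref{lem.identities}~i), $\ell(w_i)\le\ell_1+g/n_i^2$ for $i=1,2$. Using \eqref{alphabeta}, \eqref{norms} and $\theta\le1/4$, we conclude that
\begin{equation}\label{energy}
\ell(w_1)+\ell(w_2)\le2\ell_1+g\,\frac{1+4\theta}{1-\theta^2}\le\ell_1+\ell_2+5\theta g.
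\end{equation}

\smallskip
\emph{iv) The mixing entropy.} For $\tau>0$ let $v_\tau:=\min\{\sqrt\tau\,w_1,w_2\}$. Then $v_\tau=u_1\chi(f)$, where $\chi$ is the tent function on $[-\beta,\alpha]$ with slopes $\sqrt\tau/n_1$ and $-1/n_2$. Since $(\alpha+\beta)^2\le(1+\alpha^2)(1+\beta^2)$, we get from \eqref{norms}
\[
\int_\R(\chi')^2=\frac{\sqrt\tau\,(\alpha+\beta)}{n_1n_2}\le\frac{\sqrt\tau}{1-\theta^2}.
\]
On the other hand, \eqref{FK}, \eqref{neck} and \eqref{apriori} give $\ell(v_\tau)-\ell_1\ge\log(\theta/(4g))$. Lemma~\ref{lem.identities}~ii) now yields
\[
\|v_\tau\|^2\le\frac{g\sqrt\tau}{2(1-\theta^2)\log(\theta/(4g))}.
\]
We use \eqref{H} and $\int_0^\infty\tau^{-1/2}(1+\tau)^{-1}d\tau=\pi$ to obtain
\[
\int H(w_1^2,w_2^2)\,dx=\int_0^\infty\frac{\|v_\tau\|^2}{\tau(1+\tau)}\,d\tau\le\frac{\pi g}{2(1-\theta^2)\log(\theta/(4g))}.
\]
Inserting this estimate and \eqref{energy} into \eqref{two} proves the proposition.
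\end{proof}

\subsection{Sets with a smaller sum than two balls}

\begin{prop}\label{prop.competitor}
There are continuous functions $d(a)$ and $e(a)$ of $a>0$ with the following properties. For every $a>0$ there are smooth star-shaped sets $\Om_N^a\subset\R^N$ of unit measure such that
\[
\limsup_{N\to\infty}\ell_1(\Om_N^a)\le\log2-e(a),\qquad\limsup_{N\to\infty}\ell_2(\Om_N^a)\le\log2+\max\{d(a),0\}.
\]
The ratio of the perimeters of $\Om_N^a$ and $B$ tends to $1$. For large $a$ we have $d(a)>0$, and as $a\to\infty$
\begin{equation}\label{ratio}
d(a)\to0,\qquad\frac{e(a)}{d(a)}=1+\frac{\pi/2+o(1)}{\log(1/d(a))}.
\end{equation}
\end{prop}

\begin{proof}
\emph{i) The sets.} For $x\ne0$ let $\xi:=\sqrt N\,x_1/|x|$. The law $\gamma_N$ of $\xi$ under the uniform probability on the unit sphere has density proportional to $(1-\xi^2/N)_+^{(N-3)/2}$. This density is at most $Ce^{-\xi^2/4}$, and it converges pointwise to the density of the standard Gaussian measure $\gamma$. All the integrands below grow at most exponentially in $\xi$, uniformly in $N$, so we can pass to the limit by dominated convergence.

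Set
\[
V(\xi):=\log\cosh(a\xi)-\frac{a^2}2,\qquad D_N:=\{0\}\cup\big\{x\;:\;0<|x|<R\,e^{V(\xi)/N}\big\}.
\]
Then $|D_N|=\int e^Vd\gamma_N\to\int e^Vd\gamma=1$. The spherical gradient of $\xi$ has squared length $N-\xi^2$. Hence the ratio of the perimeters of $D_N$ and $B$ is
\[
\int e^{(1-1/N)V}\sqrt{1+(V')^2(N-\xi^2)/N^2}\;d\gamma_N\longrightarrow1.
\]
Let $\Om_N^a:=|D_N|^{-1/N}D_N$. The dilation factor is $1+o(1/N)$, so it changes bounded normalized eigenvalues by $o(1)$. It is thus enough to estimate the eigenvalues of $D_N$.

\smallskip
\emph{ii) The limit of the quadratic form.} Let $h$ be a linear combination of $h_\pm(\xi):=e^{\pm a\xi/2-a^2/4}$. Regarding $z$ as a function of the radius, define $w_h\in H^1_0(D_N)$ by
\[
w_h(x):=z(\varrho)\,e^{-V(\xi)/2}\,h(\xi),\qquad\varrho:=|x|\,e^{-V(\xi)/N}.
\]
In polar coordinates we find $\|w_h\|^2=\int h^2d\gamma_N$. The radial part of the Dirichlet integral is $\La\int e^{-2V/N}h^2d\gamma_N$. The tangential part is
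\[
\int(N-\xi^2)\,e^{-2V/N}\,\Big\|\frac z\varrho\,h'(\xi)-\Big(\frac{z'}N+\frac z{2\varrho}\Big)V'(\xi)h(\xi)\Big\|^2_{L^2(B)}\,d\gamma_N(\xi),
\]
where the inner norm is that of a radial function on $B$, with $\xi$ fixed. By Lemma~\ref{lem.ball}~iv), and since $N^2/(2\La R^2)\to2$, we obtain
\[
Q(w_h,w_h)\longrightarrow q(h,h),\qquad q(h,\tilde h):=\int\big(2h'\tilde h'-Vh\tilde h\big)\,d\gamma.
\]

\smallskip
\emph{iii) The two Rayleigh quotients.} The product $h_+h_-$ equals the constant $b:=e^{-a^2/2}$. The measure $h_+^2\gamma$ is the Gaussian probability measure with mean $a$ and variance $1$. Also,
\[
V(\xi)=a\xi-\frac{a^2}2-\log2+\log(1+e^{-2a\xi}).
\]
It follows that $q(h_\pm,h_\pm)=\log2-m$ and $q(h_+,h_-)=b\log2-s$, where
\[
m:=b\int e^{a\xi}\log(1+e^{-2a\xi})\,d\gamma,\qquad s:=b\int\log\big(2\cosh(a\xi)\big)\,d\gamma.
\]
The Rayleigh quotients of $h_++h_-$ and $h_+-h_-$ are therefore $\log2-e(a)$ and $\log2+d(a)$, with
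\[
e(a):=\frac{s+m}{1+b}>0,\qquad d(a):=\frac{s-m}{1-b}.
\]
The two corresponding functions $w_h$ are even and odd in $x_1$. They are thus orthogonal both in $L^2$ and for $Q$, and the min-max principle gives the bounds on $\ell_1$ and $\ell_2$.

As $a\to\infty$ we have $s\sim ab\sqrt{2/\pi}$. Moreover
\[
\int_\R e^y\log(1+e^{-2y})\,dy=\int_0^\infty\log(1+u^{-2})\,du=\pi,
\]
so that $m\sim\pi b/(a\sqrt{2\pi})$. Hence $m/s\sim\pi/(2a^2)$ and $e(a)/d(a)=1+(\pi+o(1))/a^2$. Since $\log(1/d(a))\sim a^2/2$, we obtain \eqref{ratio}.
\end{proof}

By \eqref{ratio} we can fix a value of $a$ with $e(a)>d(a)>0$. We write $\Om_N:=\Om_N^a$ for this value, and we fix $d_1,e_1$ with $d(a)<d_1<e_1<e(a)$. For all large $N$,
\begin{equation}\label{competitor}
\ell_1(\Om_N)\le\log2-e_1,\qquad\ell_2(\Om_N)\le\log2+d_1,\qquad0<d_1<e_1.
\end{equation}

\subsection{The minimizers jump}

\begin{proof}[Proof of Theorem~\ref{teo.3}]
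Problem \eqref{P} is equivalent to the minimization of
\[
\Phi_t:=t\ell_1+(1-t)\ell_2-\log2=\frac{\ell_1+\ell_2}2-\log2+\Big(\frac12-t\Big)g.
\]
The minimum is at most $\Phi_t(\Theta)=\eta_N$, where $\eta_N:=\frac N2(2^{2/N}-1)-\log2\to0$.

Fix $t_1$ with $d_1/(d_1+e_1)<t_1<1/2$, and $g_1\in(0,g_0]$ with $\omega(g_1)\le1/2-t_1$. By Proposition~\ref{prop.sum},
\begin{equation}\label{dichotomy}
\Phi_t\ge\frac{1-2t_1}4\,g-\eps_N\qquad\text{if }t\le t_1\text{ and }g\le g_1.
\end{equation}
So, for $t\le t_1$, every minimizer satisfies either $g>g_1$ or
\[
g\le\delta_N:=\frac{4(\eps_N+\eta_N)}{1-2t_1}.
\]

By \eqref{competitor}, $\Phi_{t_1}(\Om_N)\le(1-t_1)d_1-t_1e_1$, which is a negative constant. In view of \eqref{dichotomy}, for large $N$ all minimizers of $\Phi_{t_1}$ have $g>g_1$.

Now fix $t_0\in(0,t_1)$ such that $c_0:=(1-t_0)(\log2+c(g_1))-\log2>0$. By Lemma~\ref{lem.gap} and $\ell_1\ge0$, a set with $g>g_1$ has $\Phi_t\ge c_0$ for $t\le t_0$. For large $N$ such a set is not a minimizer. Therefore
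\[
t_N:=\inf\{t\in(0,1)\;:\;\text{some minimizer of }\Phi_t\text{ has }g>g_1\}\in[t_0,t_1].
\]
This proves i) and the first assertion of iii).

Let $X$ and $Y$ minimize $\Phi_s$ and $\Phi_t$, with $s<t$. Adding the inequalities $\Phi_s(X)\le\Phi_s(Y)$ and $\Phi_t(Y)\le\Phi_t(X)$ gives $g(X)\le g(Y)$, as in \cite[Lemma 3.1]{MZ}. This proves ii).

Finally, keep $N$ fixed and take minimizers along a sequence $t\uparrow t_N$. Their first two eigenvalues are bounded, so along a subsequence they converge to a point $(x,y)$. Passing to the limit in the minimality condition, we see that $t_Nx+(1-t_N)y$ is at most the minimum in \eqref{P} for $t=t_N$. By Theorem~\ref{teo.known}, there is an open minimizer for $t=t_N$ whose eigenvalues are exactly $x$ and $y$. By i), it has $g\le\delta_N$. The same argument with $t\downarrow t_N$ gives a minimizer with $g\ge g_1$.
\end{proof}

\section{Non-convexity of the attainable set}\label{sec.atta}

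\begin{proof}[Proof of Theorem~\ref{teo.2}]
For small $d>0$, by continuity we can choose $a$ with $d(a)=d-d^2$, in such a way that $a\to\infty$ as $d\to0$. For large $N$ the set $\Om_N^a$ is admissible in the definition of $G_N(d)$. Hence $\liminf_NG_N(d)\ge e(a)$, and the lower bound follows from \eqref{ratio}.

For the upper bound, let $d<\min\{c(g_0),g_0/3\}$ and let $\Om$ be admissible. For large $N$, Lemma~\ref{lem.gap} gives $g<g_0$. Since $\ell_1+\ell_2=2\ell_2-g$, Proposition~\ref{prop.sum} yields
\[
g\,(1-\omega(g))\le2d+2\eps_N.
\]
As $\omega\le1/4$, this implies $g\le3d$ for large $N$. Thus $\omega(g)\le\omega(3d)$ and $g\le2(d+\eps_N)/(1-\omega(3d))$. Using Proposition~\ref{prop.sum} once more, we get
\[
\log2-\ell_1\le d+g\,\omega(g)+2\eps_N\le d+\frac{2(d+\eps_N)\,\omega(3d)}{1-\omega(3d)}+2\eps_N.
\]
We take the supremum over $\Om$, let $N\to\infty$, and conclude by \eqref{omega}.
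\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo.1}]
Let $\Om_N$, $d_1$ and $e_1$ be as in \eqref{competitor}, and choose $d_2,e_2$ with $d_1<d_2<e_2<e_1$. By the upper bound in Theorem~\ref{teo.2}, we can fix $s\in(0,1)$ so small that
\begin{equation}\label{final}
G_N(sd_2)<se_2\qquad\text{for all large }N.
\end{equation}
Let $(x,y):=(1-s)P_\Theta+sP_{\Om_N}$. Its normalized coordinates are at most $\log2-se_1+o(1)$ and $\log2+sd_1+o(1)$.

Put $c:=s\min\{d_2-d_1,\,e_1-e_2\}$. Adding $c\la_1(B)/N$ to an eigenvalue adds $c/2$ to the normalized one. So, for large $N$, a set satisfying \eqref{forbidden} would have
\[
\ell_1\le\log2-se_2,\qquad\ell_2\le\log2+sd_2.
\]
This contradicts \eqref{final}. In particular $(x,y)\notin\E$, although it lies on a segment with endpoints in $\E$.
\end{proof}

\begin{remark}
Theorem~\ref{teo.1} also holds for quasi-open sets, with $c/2$ in place of $c$. Indeed, a quasi-open set is contained in open sets of almost the same measure, and these can be rescaled. By projection, for $N\ge N_0$ the attainable set of the first $k$ eigenvalues is not convex for any $k\ge2$.
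\end{remark}

\begin{remark}
The attainable set under a perimeter constraint, considered in \cite{AH2,MZ}, is also non-convex for large $N$. Prescribe the perimeter of $B$, among open sets of finite measure. By the isoperimetric inequality every competitor has $|\Om|\le1$, so \eqref{final} applies to it. The sets $\Theta$ and $\Om_N$ acquire the prescribed perimeter after a dilation by $1+o(1/N)$, which changes their normalized eigenvalues by $o(1)$. The proof of Theorem~\ref{teo.1} then goes through unchanged.
\end{remark}

Two questions remain. The first is to find the smallest dimension in which $\E$ is not convex; the computations in \cite{WK,AH} suggest that it is larger than $2$. The second is to close the gap between the constants $\pi/2$ and $\pi$ in Theorem~\ref{teo.2}.

\section{Appendix: the first eigenfunction of the ball in high dimension}\label{appendix}

We use the classical expansion of the $m$-th positive zero of $J_\nu$, for fixed $m$ and $\nu\to\infty$:
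\begin{equation}\label{zeros}
j_{\nu,m}=\nu+2^{-1/3}|a_m|\,\nu^{1/3}+O(\nu^{-1/3}).
\end{equation}
Here $0>a_1>a_2>\cdots$ are the zeros of the Airy function; see \cite[\S10.21(vii)]{DLMF}. In particular $j_{\nu+1,1}-j_{\nu,1}\to1$, which gives the limit $\ell_2(B)\to2$ quoted in the introduction.

\begin{lemma}\label{lem.ball}
For large $N$ the following hold, with absolute constants.
\begin{itemize}
\item[i)] $L\asymp N^{1/3}$, $A\asymp N^{1/2}$, $2j^2/N^2=1/2+O(L^{-2})$, and $\int z\,dx=2A/N$.
\item[ii)] $\max\{\sigma/2,\ \sigma-C\sigma^2/L\}\le\psi_z(\sigma)\le\sigma$ for $0<\sigma\le L$.
\item[iii)] If $v\in H^1_0(B)$ is nonnegative, radially nonincreasing and normalized, and $h=\psi_v/\psi_z$, then
\[
\|v-z\|^2\le\frac{C\ell(v)}L,\qquad\int_0^\infty\psi_z^2(h')^2\,d\sigma\le\ell(v).
\]
\item[iv)] $R\,\big\|z/|x|\big\|\to1$ and $R\,\big\|z'/N+z/(2|x|)\big\|\to0$ as $N\to\infty$.
\end{itemize}
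\end{lemma}

\begin{proof}
i) The first three claims follow from \eqref{zeros}. Rellich's identity $\int_{\partial B}|\nabla z|^2\,x\cdot n=2\La$ gives $|\nabla z|^2=2\La/N$ on $\partial B$. Integrating the equation of $z$ we find $\La\int z=(N/R)\sqrt{2\La/N}$, that is, $\int z=\sqrt{2N}/j=2A/N$.

ii) The function $Y(\sigma):=e^{\sigma/N}\psi_z(\sigma)$ is a positive multiple of $J_\nu(je^{-\sigma/N})$. Bessel's equation and the value of $|\nabla z|$ on $\partial B$ give
\[
Y''+\frac{j^2e^{-2\sigma/N}-\nu^2}{N^2}\,Y=0,\qquad Y(0)=0,\qquad Y'(0)=\frac{AR}N\sqrt{\frac{2\La}N}=1.
\]
So $Y$ is first concave and then convex. Being bounded, it is nonincreasing on the half-line where it is convex. Thus $Y'\le1$ and $Y\le\sigma$. Moreover $Y''+L^{-2}Y\ge0$, and variation of constants gives $Y\ge L\sin(\sigma/L)$ on $[0,L]$. The claim follows because $L/N\to0$.

iii) By \eqref{zeros}, the second eigenvalue of $Q$ on radial functions of $H^1_0(B)$ is $\frac N2(j_{\nu,2}^2/j^2-1)\ge L/C$. The first one is $0$, with eigenfunction $z$. Since $0\le\int vz\le1$,
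\[
\|v-z\|^2\le2\Big(1-\Big(\int vz\Big)^2\Big)\le\frac{C\ell(v)}L.
\]
The ground state representation and the substitution $|x|=Re^{-\sigma/N}$ give
\[
\ell(v)\ge\frac N{2\La}\int z^2\Big|\nabla\frac vz\Big|^2dx=\frac{N^3}{2j^2A^2}\int_0^\infty Y^2(h')^2\,d\sigma.
\]
The constant in front of the last integral equals $1$, and $Y\ge\psi_z$.

iv) Let $X:=R^2\|z/|x|\|^2$, so that $X\ge1$. An integration by parts gives $\int zz'/|x|=-\frac{N-2}2\int z^2/|x|^2$. Therefore
\[
0\le R^2\Big\|\frac{z'}N+\frac z{2|x|}\Big\|^2=\frac{j^2}{N^2}-\Big(\frac14-\frac1N\Big)X.
\]
Since $j^2/N^2\to1/4$, both limits follow.
\end{proof}

\end{document}
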